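\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\p}{{\mathfrak p}}

\begin{document}
\title{Toric dimers and elementary positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Pylyavskyy's toric line conjecture. Let $\Gamma$ be a bipartite graph on a torus, and let $A_\ell(z)$ be the part of its dimer partition function supported on a lattice line $\ell$ of the Newton polygon. We show that for every $r$ the product $A_\ell(x_1)\cdots A_\ell(x_r)$ is a polynomial with non-negative integral coefficients in the edge weights and the elementary symmetric polynomials of $x_1,\dots,x_r$. This was known for $r\le 2$; for general $r$ only Schur positivity was known.

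The coefficient of a monomial in the edge weights is a trace of a product of divided powers of Chevalley generators of $\widehat{\mathfrak{sl}}_{2k}$, acting in a tensor product of $r$ evaluation modules. We construct a basis of this tensor product in which every matrix entry of every such divided power is $e$-positive. The basis is obtained from the vectors dual to the theta functions of a long cylindrical network.
\end{abstract}

\tableofcontents

\section{Introduction}

An \emph{$r$-multiweb} on a finite bipartite graph $\Gamma$ is a function $\mu$ from the edges to $\N=\{0,1,2,\dots\}$ whose values add up to $r$ at each vertex. A \emph{coloring} of $\mu$ is an ordered decomposition $\mu=M_1+\dots+M_r$ into perfect matchings.

Denote by $e_j$ the $j$-th elementary symmetric polynomial in $x_1,\dots,x_r$, with $e_0=1$, and put $e_\lambda=e_{\lambda_1}e_{\lambda_2}\cdots$. Set
$$
\Lambda:=\Q[e_1,\dots,e_r,e_r^{-1}],\qquad \Lambda_+:=\N[e_1,\dots,e_r,e_r^{-1}].
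$$
The elements of $\Lambda_+$ are called \emph{$e$-positive}. If such an element is a polynomial in the $x$'s, it lies in $\N[e_1,\dots,e_r]$.

When $\Gamma$ is drawn on a torus, the colorings of $\mu$ can be counted according to the homology classes of the matchings. In this paper we show that this count is $e$-positive when the classes are confined to a line.

\subsection{Dimers on a torus and symmetric polynomials.}

\subsubsection{Winding polynomials}
Let $\Gamma$ be embedded in a torus $\T$. We make no assumption on the faces. Orient the edges from black to white and fix a perfect matching $M_0$. The \emph{height} of a perfect matching $M$ is the class $h(M)\in H_1(\T,\Z)$ of the cycle $M-M_0$. The convex hull of the heights is the Newton polygon.

Let $\ell\subset H_1(\T,\Z)$ be a lattice line with primitive direction $\gamma$, containing at least one height. Let $h_*$ be the first height on $\ell$ in the direction $\gamma$. For $h(M)\in\ell$ write $h(M)=h_*+n(M)\gamma$. Assign a variable $w_E$ to each edge $E$. The \emph{slice polynomial} is
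$$
A_\ell(z):=\sum_{h(M)\in\ell}z^{n(M)}\prod_{E\in M}w_E=\sum_{j\geq 0}H_jz^j.
$$
Up to normalization, the $H_j$ at the interior points of the Newton polygon are Hamiltonians of the dimer integrable system of \cite{GK}. The \emph{winding polynomial} of an $r$-multiweb $\mu$ is
$$
F_{\mu,\ell}:=\sum_{\substack{M_1+\dots+M_r=\mu\\ h(M_1),\dots,h(M_r)\in\ell}}x_1^{n(M_1)}\cdots x_r^{n(M_r)}.
$$
It is the coefficient of $\prod_Ew_E^{\mu(E)}$ in $A_\ell(x_1)\cdots A_\ell(x_r)$.

\subsubsection{The toric line conjecture}
Our main result is Conjecture 1.3 of \cite{P2}.

\begin{theorem}\label{main}
For every bipartite graph on a torus, every lattice line $\ell$, every $r\ge 1$ and every $r$-multiweb $\mu$, the polynomial $F_{\mu,\ell}$ is $e$-positive. Equivalently,
$$
A_\ell(x_1)\cdots A_\ell(x_r)\in\N[w][e_1,\dots,e_r].
$$
\end{theorem}

Factor $A_\ell(z)=H_0\prod_j(1+\rho_jz)$, and let $m_\lambda$ be the monomial symmetric function. By the dual Cauchy identity, the coefficient of $e_\lambda$ in the product above is $H_0^rm_\lambda(\rho)$. Taking $r=\lambda_1$ we get

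\begin{corollary}
For every partition $\lambda$, the expression $H_0^{\lambda_1}m_\lambda(\rho)$ is a polynomial in the edge weights with non-negative integral coefficients.
\end{corollary}

\subsection{Colored particles on a circle.}\label{particles}

Fix $k\ge2$ and put $N=2k$. We call the elements of $\Z/N\Z$ \emph{sites}, and the elements of $[r]=\{1,\dots,r\}$ \emph{colors}. A \emph{configuration} $C$ assigns to each site $i$ a set $C_i\subset[r]$, so that every color occurs at exactly $k$ sites. Its \emph{weight} is the vector $(|C_i|)_i$. Let $\V$ be the free $\Q[x_1^{\pm1},\dots,x_r^{\pm1}]$-module spanned by the configurations, and $\V(x)$ its extension to the field $\Q(x)=\Q(x_1,\dots,x_r)$.

For $a\in\N$ define an operator $E_i^{(a)}$ on $\V$. It sends $C$ to the sum, over all $a$-element subsets $S\subset C_i\setminus C_{i+1}$, of the configurations obtained by moving the colors in $S$ from $i$ to $i+1$. If $i=0$, the summand is multiplied by $\prod_{\alpha\in S}x_\alpha$. The move of a single particle is called a \emph{hop at $i$}.

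\begin{theorem}\label{basis}
The space $\V(x)$ has a basis of weight vectors in which all matrix entries of all operators $E_i^{(a)}$ belong to $\Lambda_+$.
\end{theorem}

Up to a power of $e_r$, every winding polynomial is the trace of a product of the $E_i^{(a)}$ on a weight space, for a suitable $k$. So Theorem \ref{basis} implies Theorem \ref{main}.

The basis is constructed as follows. We apply a long generic product of the operators $\sum_at^aE_i^{(a)}$ to a vacuum vector. The result is a vector valued function on a cluster variety, and we expand it in theta functions. The coefficients $b_m\in\V$ of this expansion are transformed by the $E_i^{(a)}$ with non-negative integral coefficients. The main step is to show that, after multiplication by a large power of $e_r$, all products $e_\lambda B_p$ occur among the $b_m$, where $\{B_p\}$ is a single finite basis of $\V(x)$. Thus positivity over $\N$ becomes positivity over $\Lambda_+$ in a module of finite rank, where traces can be taken.

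\subsection{Further perspectives.}

The dimer Hamiltonians have commuting $q$-deformations \cite{GK}. We work at $q=1$ only, and the coefficients we obtain count broken lines in a scattering diagram.

\begin{problem}
Prove a $q$-analog of Theorem \ref{main}, and describe the coefficients of $F_{\mu,\ell}$ directly in terms of $\mu$.
\end{problem}

\subsection{Historical remarks}

For positive numerical edge weights the spectral curve is a Harnack curve \cite{KOS}, and the polynomials $A_\ell$ have real roots by a theorem of Kornev; see the account in \cite{P2}. Pylyavskyy \cite{P2} proved that $F_{\mu,\ell}$ is Schur positive, conjectured Theorem \ref{main}, and proved it for two colors. He writes $F_{\mu,\ell}$ as a trace by sweeping a circle around the torus, and then uses the Kazhdan--Lusztig basis of the affine symmetric group. Our Section \ref{sectrace} is a variant of his first step, written in the ladder form of \cite{CKM}.

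For a graph on an annulus all heights lie on one line, so no colorings are discarded. By \cite[Theorem 1.5]{P1}, this special case of Theorem \ref{main} is equivalent to Stembridge's interval-product conjecture \cite{St} for partitions with at most $r$ columns. It was proved in \cite{P1} for $r\le4$. Related results on chromatic symmetric functions are Hikita's proof of the Stanley--Stembridge conjecture \cite{H}, its graded version \cite{O}, and its extension to proper circular arc graphs \cite{V}.

We do not claim the idea of deducing $e$-positivity from the positivity of wall-crossing; to our understanding it already underlies \cite{O}. Its prototype is the fact that Chebyshev polynomials of a loop are theta functions, see \cite{MQ}. What we add is the finite basis over $\Lambda$, which is what the torus requires.

The $\Lambda$-module spanned by our basis is a version of the global Weyl module of \cite{CP}. The factorization $e_\lambda B_p$ is an analog of the description by Beck and Nakajima \cite{BN} of canonical bases at level zero, where Schur functions appear in place of the $e_\lambda$. That dimer partition functions are regular functions on a cluster variety, with the face weights as cluster Poisson coordinates, is an idea of Goncharov and Kenyon \cite{GK}. Lemma \ref{regular} is the form of it which we need. Proposition \ref{space} is close to the sagbi theorem of Sottile and Sturmfels \cite{SS}.

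\subsection{The structure of the paper.}

In Section \ref{sectrace} we deduce Theorem \ref{main} from Theorem \ref{basis}.

In Section \ref{sectheta} we state the results on theta functions which we use. Together with the existence of a maximal green sequence for one family of quivers, they are the only non-elementary input. One of them, Theorem \ref{val}, is quoted from the preprint \cite{CMMM}.

In Section \ref{seccyl} we define the vectors $b_m$ and show that the $E_i^{(a)}$ act on them positively.

In Section \ref{seccirc} we prove the factorization property.

In Section \ref{secbasis} we construct the basis and prove Theorem \ref{basis}.

\section{From torus graphs to traces}\label{sectrace}

\begin{proposition}\label{trace}
Suppose that $F_{\mu,\ell}\neq0$. Then for some $k\ge2$ there is a product $T$ of operators $E_i^{(a)}$, and a weight space of $\V$ preserved by $T$, on which the trace of $T$ equals $e_r^dF_{\mu,\ell}$ for some $d\in\Z$.
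\end{proposition}

\begin{proof}
{\it Step 1. Position of the graph.} Choose coordinates on $\T$ in which $\gamma$ is the class of a horizontal circle, oriented to the right. Replacing an edge of multiplicity $a$ by a path of odd length with multiplicities $a,r-a,a,\dots,a$ changes neither the colorings nor the heights.

Isotope $\Gamma$ into a generic position in which all edges leave the black vertices upwards and enter the white vertices from below. Along an edge, starting from its black end, the critical points of the vertical coordinate form a sequence maximum, minimum, \dots, maximum, minimum. Insert a white vertex at each maximum and a black vertex at each minimum. Now every edge goes strictly up from its black end to its white end. We may assume that the vertices lie on distinct horizontal circles.

The intersections of $\Gamma$ with a horizontal circle containing no vertex are called \emph{strands}. Fix an initial such circle. The difference between the numbers of its strands used by $M$ and by $M'$ is the intersection number of $M-M'$ with $\gamma$. So there is an integer $k_0$ such that $h(M)\in\ell$ if and only if $M$ uses exactly $k_0$ strands of the initial circle.

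{\it Step 2. Layouts.} A \emph{layout} of a horizontal circle places its strands at distinct sites, respecting the cyclic order, and declares each remaining site to be either \emph{empty} or \emph{full}. We call these remaining sites \emph{spare}. A layout determines a weight: the multiplicity $\mu$ at a strand, $0$ at an empty site, and $r$ at a full site. On a pair of adjacent sites the operators $E_i^{(|S|)}$ and $E_i^{(r-|S|)}$ act, up to a monomial in the $x$'s, by
$$
(S,\varnothing)\longmapsto(\varnothing,S),\qquad ([r],S)\longmapsto(S,[r]).
$$
So an empty site can be moved to the left, and a full site to the right, past any neighbor, without changing the colors on the strands. In this way the spare sites can be put in any position in the cyclic order. Moving one spare site past all the other $N-1$ sites rotates the layout by one step. Hence, if there is a spare site, these moves transform a layout into any other layout of the same circle with the same numbers of empty and of full sites.

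{\it Step 3. Vertices.} Let the edges at a vertex have multiplicities $\mu_1,\dots,\mu_g$ from left to right. If the vertex is black, bring one full site followed by $g-1$ empty sites to consecutive positions $i+1,\dots,i+g$ in the appropriate gap between the strands. Then apply successively
$$
E_{i+1}^{(r-\mu_1)},\quad E_{i+2}^{(r-\mu_1-\mu_2)},\quad\dots,\quad E_{i+g-1}^{(\mu_g)}.
$$
This produces each ordered partition of $[r]$ into sets of sizes $\mu_1,\dots,\mu_g$ exactly once. If the vertex is white, bring its strands to consecutive positions $i+1,\dots,i+g$ and apply successively
$$
E_{i+1}^{(\mu_1)},\quad E_{i+2}^{(\mu_1+\mu_2)},\quad\dots,\quad E_{i+g-1}^{(r-\mu_g)}.
$$
The result is zero unless the $g$ color sets are disjoint. If they are disjoint, we get $g-1$ empty sites and one full site.

{\it Step 4. The trace.} Choose a layout of the initial circle with so many empty and full sites that neither kind runs out while the circle sweeps once around $\T$. Put $k=k_0+\#\{\text{full sites}\}$. By adding spare sites of one kind we arrange that $N=2k$. Sweep the circle around the torus using Steps 2 and 3. The number of strands and their total multiplicity return to their initial values, and hence so do the numbers of empty and of full sites. So we can finish by restoring the initial layout. Let $T$ be the product of all the operators used.

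In a configuration of the initial weight, each color occupies all full sites, and so exactly $k_0$ strands. Thus the trace of $T$ on this weight space is a sum over the colorings of $\mu$ with all heights on $\ell$. A coloring contributes $\prod x_\alpha^{\omega_\alpha}$, where $\omega_\alpha$ is the number of hops of the color $\alpha$ at the site $0$.

Draw the process on the torus $(\R/N\Z)\times\{\text{time}\}$. The strands trace out a copy of $\Gamma$, with the same cyclic order as before on every horizontal circle. So the new embedding differs from the old one by a homeomorphism taking oriented horizontal circles to oriented horizontal circles. Such a homeomorphism preserves $\gamma$. A spare site carries either both or neither of two given colors $\alpha,\beta$. Hence the difference of the trajectories of $\alpha$ and $\beta$ is the image of the cycle $M_\alpha-M_\beta$. Its class is $(n(M_\alpha)-n(M_\beta))\gamma$, and so
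$$
\omega_\alpha-\omega_\beta=n(M_\alpha)-n(M_\beta).
$$
Finally, $\sum_\alpha\omega_\alpha$ is determined by $T$, and $\sum_\alpha n(M_\alpha)$ by $\mu$. Therefore $d:=\omega_\alpha-n(M_\alpha)$ depends neither on $\alpha$ nor on the coloring.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}, assuming Theorem \ref{basis}.}
The matrix of $T$ in the basis of Theorem \ref{basis} has entries in the semiring $\Lambda_+$. The trace on a weight space is a sum of some of its diagonal entries. So $e_r^dF_{\mu,\ell}\in\Lambda_+$. \hfill$\square$

\section{Scattering diagrams and theta functions}\label{sectheta}

\subsection{Seeds.}

By a \emph{seed} we mean a lattice $A$, a finite set $\F$, vectors $y_f\in A$ and linear forms $\kappa_f:A\to\Z$, where $f\in\F$, such that
\begin{itemize}
\item the $y_f$ are linearly independent, and $\kappa=(\kappa_f):A\to\Z^\F$ is onto;
\item the matrix $\kappa_f(y_g)$ is skew-symmetric.
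\end{itemize}
This matrix defines the quiver of the seed. We write $t^a$, $a\in A$, for the Laurent monomials, and $[t^a]H$ for the coefficient of $t^a$ in $H$. If it is non-zero, we call $a$ an \emph{exponent} of $H$. Put $Y_f=t^{y_f}$, and $Y^\nu=\prod Y_f^{\nu_f}$ for $\nu\in\N^\F$.

To recover the usual language, choose a basis of $A$ whose dual basis contains the $\kappa_f$. The corresponding monomials form an extended cluster with invertible frozen variables and an exchange matrix of full rank. The $Y_f$ are its $\hat y$-variables.

For $0\ne\nu\in\N^\F$ consider the derivation $t^a\mapsto\langle\kappa(a),\nu\rangle Y^\nu t^a$. These derivations span a Lie algebra graded by $\nu$. Let $G$ be the corresponding pro-unipotent group. A set $\Sigma$ of vectors $\nu$ closed under addition defines a subgroup $G_\Sigma$. Its elements act by
$$
t^a\longmapsto t^a\Bigl(1+\sum_{\nu\in\Sigma}c_\nu(a)Y^\nu\Bigr).
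$$
For $Q\in\R^\F$ we write $G_{Q<0}$ for the subgroup defined by $\langle Q,\nu\rangle<0$, and similarly $G_{Q>0}$. The point $Q$ is \emph{generic} if $\langle Q,\nu\rangle\ne0$ for all $\nu\neq 0$. An element of $G$ is \emph{supported on} $\F'\subset\F$ if it lies in the subgroup defined by the $\nu$ with support in $\F'$.

Each coefficient computed below involves only finitely many $\nu$. So in each argument we work modulo the $Y^\nu$ of sufficiently large degree, without further mention.

\subsection{Theta functions.}

A \emph{wall} is a pair $({\mathfrak d},\varphi)$. Here ${\mathfrak d}\subset\R^\F$ is a closed convex polyhedral cone of codimension one, contained in $\nu^\perp$ for a primitive $\nu\in\N^\F$, and $\varphi\in1+Y^\nu\N[[Y^\nu]]$. Crossing the wall from the side $\langle\cdot,\nu\rangle>0$ to the other side acts by the element
$$
t^a\longmapsto t^a\varphi^{\langle\kappa(a),\nu\rangle}
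$$
of $G$. Crossing it backwards acts by the inverse.

\begin{theorem}[\cite{GHKK}]\label{ghkk}
A seed determines a collection of walls, finite modulo each degree, and series $\theta_p=t^p(1+\sum_{\nu\ne0}c_\nu Y^\nu)$, $p\in A$, with the following properties.

i) The composition of the wall-crossings along a general path from the positive orthant to a generic point $Q$ depends only on $Q$. We denote it by $\p_Q$.

ii) For generic $Q$, the series $\p_Q\theta_p$ has coefficients in $\N$.

iii) Given $p,m\in A$, one has $[t^m]\,\p_Q\theta_p=\delta_{p,m}$ for all generic $Q$ sufficiently close to $\kappa(m)$.

iv) Let $\F'\subset\F$. Setting $Y_f=0$ for $f\notin\F'$ turns $\p_Q$ and $\theta_p$ into the corresponding objects for the seed $(A,\F')$ and the point $Q|_{\F'}$.
\end{theorem}

The walls form the cluster scattering diagram, which is pulled back from $\R^\F$ by $\kappa$. Its existence, and the positivity built into our definition of a wall, are Theorems 1.12 and 1.13 of {\it loc.\ cit.} By Theorem 3.5 there, $\p_Q\theta_p$ is the sum over the broken lines ending at $Q$, which gives ii). Part iii) says that a broken line with final exponent $m$ which ends near $\kappa(m)$ is straight; see the proof of Proposition 6.4 there. Part iv) follows from the uniqueness of the scattering diagram.

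Let $\U$ be the space of Laurent polynomials $H$ over $\Q$ with the following property:
\begin{equation}\label{div}
\begin{array}{l}
\text{if $\kappa_f(a)=-d<0$, then the part of $H$ with exponents}\\
\text{on the line $a+\Z y_f$ is divisible by $(1+Y_f)^d$.}
\end{array}
\end{equation}
This says that $H$ remains a Laurent polynomial after any single mutation. So $\U$ is a ring. Since the rank is full, it is the upper cluster algebra \cite[Corollary 1.9]{BFZ}.

\begin{theorem}[{\cite[Proposition 0.14]{GHKK}, \cite[Theorem A.1.5]{Q}}]\label{fg}
If the quiver has a maximal green sequence, then the $\theta_p$, $p\in A$, are Laurent polynomials and form a basis of $\U$.
\end{theorem}

\begin{theorem}[Valuative independence, {\cite[Theorem 1.1(1)]{CMMM}}]\label{val}
In the situation of Theorem \ref{fg}, let $H=\sum c_m\theta_m\in\U$, let $\xi:A\to\Z$ be linear, and let $c\in\Z$. If $\xi\ge c$ on all exponents of $H$, then $\xi\ge c$ on all exponents of every $\theta_m$ with $c_m\ne0$.
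\end{theorem}

\subsection{Moving the base point.}

\begin{lemma}\label{move}
i) For generic $Q$ one has $\p_Q\in G_{Q<0}$.

ii) Let $Q_0$ and $Q=Q_0+u$ be generic. If $\p_{Q_0}$ is supported on $\{f:u_f=0\}$, then $\p_Q=g_-\p_{Q_0}$ with $g_-\in G_{u<0}$.
\end{lemma}

\begin{proof}
Let $g\in G$ be the transport from the positive orthant to the negative one. Compute it along the line $Q+\tau\rho$, where $\rho$ is a general positive vector and $\tau$ runs from $+\infty$ to $-\infty$. The walls met before $Q$ have $\langle Q,\nu\rangle<0$, and those met after $Q$ have $\langle Q,\nu\rangle>0$. Thus
\begin{equation}\label{fact}
\p_Q\in G_{Q<0},\qquad g\,\p_Q^{-1}\in G_{Q>0}.
\end{equation}
These two subgroups intersect trivially, so (\ref{fact}) characterizes $\p_Q$.

The Lie algebra of $G_{Q_0>0}$ is the direct sum of the two subalgebras singled out by the sign of $\langle Q,\nu\rangle$. So we can write
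$$
g\,\p_{Q_0}^{-1}=g_+g_-,\qquad g_+\in G_{Q_0>0}\cap G_{Q>0},\quad g_-\in G_{Q_0>0}\cap G_{Q<0}.
$$
In particular $g_-\in G_{u<0}$. By the assumption on the support, $\p_{Q_0}\in G_{Q<0}$. Hence $g_-\p_{Q_0}$ satisfies (\ref{fact}).
\end{proof}

\section{Theta functions on a cylinder}\label{seccyl}

From now on $k$ and $r$ are fixed, and we use the notation of Section \ref{particles}.

\subsection{Arrays and the generating vector.}

An \emph{array of length $L$} is a collection of integers $a=(a_{i,s})$, where $i\in\Z/N\Z$, $1\le s\le2L$ and $i\equiv s \pmod 2$. The entries with a given $s$ form the \emph{layer} $s$. The layers $2j-1$ and $2j$ form the \emph{period} $j$. We denote by $A_L$ the lattice of arrays, by $\varepsilon_{i,s}$ its standard basis, by $|a|$ the sum of the entries of $a$, and by $a|_R$ the array formed by its first $R$ periods.

For a non-negative array put
$$
E^a:=\Bigl(\prod_{i\text{ odd}}E_i^{(a_{i,1})}\Bigr)\Bigl(\prod_{i\text{ even}}E_i^{(a_{i,2})}\Bigr)\cdots\Bigl(\prod_{i\text{ even}}E_i^{(a_{i,2L})}\Bigr).
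$$
The factors within a layer commute, since they involve disjoint pairs of sites. Note that the layer $2L$ acts first.

The \emph{vacuum} $v$ is the configuration with $C_i=[r]$ for even $i$ and $C_i=\varnothing$ for odd $i$. Set
$$
\Phi_L:=\sum_at^a\,E^av\ \in\ \Q[t_{i,s}]\otimes_\Q\V.
$$
Let ${\mathcal P}_L\subset\Q[t_{i,s}]$ be the span of the coordinates of $\Phi_L$ in a $\Q$-basis of $\V$.

In $\Phi_L$ the colors move independently. Namely, call an array of $0$'s and $1$'s \emph{legal} if the hops it prescribes can be performed, beginning with the layer $2L$, by $k$ particles of one color which start at the even sites. Let $\Delta_{I,d}$ be the sum of $t^a$ over the legal arrays which bring the particles to the set $I$ and make $d$ hops at the site $0$. Then the coordinates of $\Phi_L$ in the monomial basis are the products
\begin{equation}\label{prod}
\Delta_{I_1,d_1}\cdots\Delta_{I_r,d_r}.
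\end{equation}
In particular all exponents of elements of ${\mathcal P}_L$ have entries in $\{0,\dots,r\}$.

\subsection{The seed.}

Let $\F_L$ be the set of pairs $f=(i,s)$ with $2\le s\le2L-1$ and $i\not\equiv s\pmod 2$. We call them \emph{faces}; they are the inner faces of the hexagonal network on a cylinder along which the particles move. Put
$$
y_{i,s}:=\varepsilon_{i,s+1}-\varepsilon_{i,s-1},\qquad
\kappa_{i,s}(a):=a_{i-1,s}+a_{i+1,s}-a_{i,s-1}-a_{i,s+1}.
$$
The $y_f$ are independent. The map $\kappa$ is onto, since one can solve for $a_{i,s+1}$ layer by layer. Consider the quiver on $\F_L$ with the arrows
$$
(i,s)\longrightarrow(i\pm1,s+1),\qquad (i,s+2)\longrightarrow(i,s).
$$
Then $\kappa_f(y_g)$ is $1$ if there is an arrow $g\to f$, is $-1$ if there is an arrow $f\to g$, and is $0$ otherwise. So we get a seed.

Its quiver is the mutable part of the standard quiver of the word
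$$
(1,3,\dots,N-1,\ 2,4,\dots,N)^L
$$
for the Cartan matrix of type $A_{N-1}^{(1)}$. Such quivers have maximal green sequences, for any word and any symmetrizable generalized Cartan matrix \cite[Section 4]{SW}. So Theorems \ref{fg} and \ref{val} apply. We denote the upper cluster algebra by $\U_L$.

\begin{lemma}\label{regular}
One has ${\mathcal P}_L\subset\U_L$. All exponents of elements of ${\mathcal P}_L$ satisfy
\begin{equation}\label{ineq}
a_{i,s}\ge0\ \text{ for all }i,s,\qquad a_{i,2L-1}\le a_{i\pm1,2L}\le r\ \text{ for odd }i.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{prod}) it suffices to consider $r=1$. A hop at an odd site $i$ in the layer $2L-1$ is possible only if the layer $2L$ has filled the site $i$ and vacated the site $i+1$. This gives (\ref{ineq}).

Let $a$ be legal and $f=(i,s)$. If $a_{i,s-1}=a_{i,s+1}=1$, then between these two hops the site $i$ was refilled and the site $i+1$ was vacated, so $\kappa_f(a)=0$. Therefore $\kappa_f(a)<0$ only if $a_{i\pm1,s}=0$ and exactly one of $a_{i,s\pm1}$ equals $1$. In this case $\kappa_f(a)=-1$, and the layer $s$ does not touch the sites $i,i+1$. So the hop can equally well be made in either of the layers $s\pm1$. Thus the terms of $\Delta_{I,d}$ with $\kappa_f<0$ split into pairs $t^a(1+Y_f)$, which is (\ref{div}).
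\end{proof}

\begin{proposition}\label{space}
The space ${\mathcal P}_L$ consists of all elements of $\U_L$ whose exponents satisfy (\ref{ineq}).
\end{proposition}

\begin{proof}
In this proof we order the arrays lexicographically, reading first the layer $2L$, then the layer $2L-1$, and so on. Let $0\neq H\in\U_L$ satisfy (\ref{ineq}), and let $a$ be its largest exponent. It is enough to find a product (\ref{prod}) with the largest exponent $a$. Indeed, we can then subtract a multiple of it from $H$ and use induction.

{\it Step 1. The array $a$ is monotone: $a_{i,s}\le a_{i\pm1,s+1}$ for all $s<2L$.}
By symmetry it suffices to treat the sign $+$. Call a layer $s<2L$ \emph{bad} if $H$ has an exponent $a'$ which agrees with $a$ in all layers beyond $s+1$, and satisfies $a'_{j,s}>a'_{j+1,s+1}$ for some $j$. By (\ref{ineq}) the layer $2L-1$ is not bad. We show that if $s\le2L-2$ is bad, then so is $s+1$. It follows that no layer is bad, and taking $a'=a$ gives the claim.

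Let $a'$ and $j$ be as above. If $a'_{j-1,s+1}>a'_{j,s+2}$, then $s+1$ is bad. Otherwise put $f=(j,s+1)$. Then
$$
d:=-\kappa_f(a')=(a'_{j,s}-a'_{j+1,s+1})+(a'_{j,s+2}-a'_{j-1,s+1})>a'_{j,s+2}-a'_{j-1,s+1}\ge0.
$$
For $c>0$ the array $a'+cy_f$ is larger than $a$, so it is not an exponent of $H$. By (\ref{div}), $H$ must therefore have an exponent $a''=a'-cy_f$ with $c\ge d$. It agrees with $a$ beyond the layer $s+2$, and
$$
a''_{j,s+2}=a'_{j,s+2}-c<a'_{j-1,s+1}=a''_{j-1,s+1}.
$$
So $s+1$ is bad.

{\it Step 2.} By Step 1 and (\ref{ineq}), the entries of $a$ lie in $\{0,\dots,r\}$. So $a=\chi^1+\dots+\chi^r$, where $\chi^\alpha$ is the indicator of the entries which are at least $\alpha$. Each $\chi=\chi^\alpha$ is monotone. It is legal: a hop at $i$ in a layer $s<2L$ comes right after hops at $i-1$ and at $i+1$, and any hop in the layer $2L$ is allowed. So $t^\chi$ occurs in some $\Delta_{I,d}$.

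The total number of hops at each site is determined by $(I,d)$. Since $\chi_{i,s}\le\chi_{i,s+2}$, the hops of $\chi$ at each site occupy the layers with the largest possible numbers. So $\chi$ is the largest exponent of $\Delta_{I,d}$. The product of these $r$ polynomials has the largest exponent $a$.
\end{proof}

\subsection{The dual vectors.}

By Lemma \ref{regular} and Theorem \ref{fg} there is a unique finite expansion
\begin{equation}\label{expand}
\Phi_L=\sum_{m\in A_L}\theta_m\,b_m,\qquad b_m\in\V.
\end{equation}
Let $S_L:=\{m\in A_L:b_m\ne0\}$. By Theorem \ref{ghkk} iii),
\begin{equation}\label{coef}
b_m=[t^m]\,\p_Q\Phi_L\qquad\text{for generic $Q$ close to $\kappa(m)$.}
\end{equation}

\begin{corollary}\label{indep}
The $\theta_m$, $m\in S_L$, form a basis of ${\mathcal P}_L$. The vectors $b_m$, $m\in S_L$, are linearly independent over $\Q$.
\end{corollary}

\begin{proof}
By (\ref{expand}), ${\mathcal P}_L$ lies in the span of these $\theta_m$. Each of them occurs in a coordinate of $\Phi_L$. So by Theorem \ref{val} its exponents satisfy (\ref{ineq}), and by Proposition \ref{space} it lies in ${\mathcal P}_L$. Thus the rank of the tensor $\Phi_L$ is $\dim{\mathcal P}_L=|S_L|$, which gives the second claim.
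\end{proof}

From now on $<$ denotes the lexicographic order in which \emph{the layer $1$ is read first}, then the layer $2$, and so on. In this order $y_f<0$. Also $|y_f|=0$. Comparing the coefficients of $t^a$ in (\ref{expand}), we see that $E^av-b_a$ is a combination of the $b_m$ with $m>a$ and $|m|=|a|$. Inverting these unitriangular relations on the finite set $S_L$, we get for every non-negative $a\in A_L$
\begin{equation}\label{tri}
E^av-b_a\ \in\ {\rm span}_\Q\{E^mv:\ m\in S_L,\ m>a,\ |m|=|a|\}.
\end{equation}
Adding $y_f$ does not change the number of hops at any site. So the same inversion shows that $b_m$ is a weight vector.

\begin{proposition}\label{pos}
Let $c$ be a non-negative array of length $1$, and $m\in A_L$. Then $E^cb_m$ is a linear combination with coefficients in $\N$ of the vectors $b_{m'}$, $m'\in S_{L+1}$.
\end{proposition}

\begin{proof}
Write the arrays of length $L+1$ as pairs in $A_1\oplus A_L$, and the variables as $(t',t'')$. Then $\Phi_{L+1}=\sum_c(t')^cE^c\,\Phi_L(t'')$. The faces $(i,s)\in\F_{L+1}$ with $s\ge4$ form a copy $\F''$ of $\F_L$. For these faces $y_f$ and $\kappa_f$ involve only the summand $A_L$.

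Choose a generic $Q$ whose restriction $Q''$ to $\F''$ is close to $\kappa(m)$, and whose other coordinates are very large and positive. Every $\nu$ of bounded degree with $\langle Q,\nu\rangle<0$ is then supported on $\F''$. By Lemma \ref{move} i) and Theorem \ref{ghkk} iv), $\p_Q$ fixes the variables $t'$ and acts on the variables $t''$ as $\p_{Q''}$. So by (\ref{coef}) and (\ref{expand}),
$$
E^cb_m=[t^{(c,m)}]\,\p_Q\Phi_{L+1}=\sum_{m'}\bigl([t^{(c,m)}]\,\p_Q\theta_{m'}\bigr)\,b_{m'}.
$$
The coefficients lie in $\N$ by Theorem \ref{ghkk} ii).
\end{proof}

\section{Constant periods and elementary symmetric polynomials}\label{seccirc}

\subsection{Admissible arrays.}

\begin{lemma}\label{circle}
If $c$ is the array of length $1$ with all entries equal to $j$, $0\le j\le r$, then $E^cv=e_jv$.
\end{lemma}

\begin{proof}
The even layer moves a set $S_i$ of $j$ colors from each even site $i$ to $i+1$. The odd layer must move all of $S_i$ on to $i+2$, which requires $S_i\subset S_{i+2}$. So all $S_i$ are equal to one set $S$. The result is $\prod_{\alpha\in S}x_\alpha\cdot v$, and we sum over $S$.
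\end{proof}

We now allow infinite arrays, with layers $s=1,2,\dots$, and with entries in $\{0,\dots,r\}$.

\begin{definition}
An infinite array $p$ is \emph{$R$-stable} if all its entries in the periods $R,R+1,\dots$ equal $r$. It is \emph{admissible} if it is $R$-stable for some $R\ge 1$, and for every $L$ all exponents of $\theta_{p|_L}$ have entries at most $r$.
\end{definition}

For such an array, the relevant walls do not involve the stable part.

\begin{lemma}\label{shallow}
Let $p$ be admissible and $R$-stable, let $L\ge R$, and put $\pi=\kappa(p|_L)$. Let $Q_0=\pi+\epsilon\rho$, where $\rho$ is a general positive vector and $\epsilon>0$ is small. Then $\p_{Q_0}$ is supported on $\F_R$.
\end{lemma}

\begin{proof}
Write $p$ for $p|_L$. Since the walls are cones, we can compute $\p_{Q_0}$ along the path $\rho+\tau\pi$, $0\le\tau\le1/\epsilon$. It crosses each wall from the positive side, and each wall it crosses has $\langle\pi,\nu\rangle<0$. Call a face $(i,s)$ \emph{deep} if $s\ge2R-2$. The faces which are not deep belong to $\F_R$.

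Suppose that the path crosses a wall with $\varphi\ne1$ whose vector $\nu$ has a deep face in its support, and take the first such crossing. Let $\theta'$ and $\theta''$ be the transports of $\theta_p$ to points just before and just after it. For a face which is not deep, $y_f$ vanishes in the layers $s\ge2R-1$. So the earlier crossings do not alter the exponents in these layers. By admissibility, all exponents of $\theta'$ have entries at most $r$ there.

Put $d=-\langle\pi,\nu\rangle>0$. The function $\langle\kappa(\cdot),\nu\rangle$ is preserved by the crossing. The part of $\theta'$ on which it equals $-d$ is $\varphi^d$ times the corresponding part of $\theta''$. The latter contains $t^p$ and has non-negative coefficients. Hence $\theta'$ contains $t^pY^{j\nu}$ for some $j\ge1$.

Take a face $(i,s)$ in the support of $\nu$ with the largest $s$. It is deep, so $s+1\ge2R-1$. The exponent of $t_{i,s+1}$ in $t^pY^{j\nu}$ is then $r+j\nu_{i,s}>r$. This is a contradiction.
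\end{proof}

\subsection{The factorization.}

Here is the key step of the proof.

\begin{theorem}\label{factor}
Let $p$ be admissible and $R$-stable. Let $r\ge\lambda_{R+1}\ge\dots\ge\lambda_L\ge0$. Let $m\in A_L$ be the array with $m|_R=p|_R$ whose period $j$ has all entries equal to $\lambda_j$, for $R<j\le L$. Then
$$
b_m=e_{\lambda_{R+1}}\cdots e_{\lambda_L}\;b_{p|_R}.
$$
\end{theorem}

\begin{proof}
Put $\lambda_R=r$, and take $\pi$ and $Q_0$ as in Lemma \ref{shallow}. Let $u=\kappa(m)-\pi$. It vanishes on $\F_R$. Its other coordinates are
$$
u_{i,2j}=\lambda_j-\lambda_{j+1},\qquad u_{i,2j+1}=-(\lambda_j-\lambda_{j+1}),\qquad R\le j<L.
$$
The point $Q=Q_0+u$ is generic and close to $\kappa(m)$. By (\ref{coef}) and Lemmas \ref{shallow} and \ref{move} ii),
\begin{equation}\label{first}
b_m=[t^m]\,g_-\p_{Q_0}\Phi_L,\qquad g_-\in G_{u<0}.
\end{equation}

Let us show that $g_-$ can be omitted. Consider the linear forms
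$$
\sigma_j(a):=\sum_{s>2j}(-1)^s\sum_ia_{i,s},\qquad
\sigma:=\sum_{j=R}^{L-1}(\lambda_j-\lambda_{j+1})\,\sigma_j.
$$
If $E^av\ne0$, then $\sigma_j(a)$ is the number of particles at the odd sites after the layers $s>2j$ have acted. So $\sigma\ge0$ on the exponents of $\Phi_L$. Clearly $\sigma(m)=0$. Next, $\sigma_j(y_{i,s})$ equals $-1$ for $s=2j$, equals $1$ for $s=2j+1$, and vanishes otherwise. Therefore
$$
\sigma(y_f)=-u_f\qquad\text{for all }f\in\F_L.
$$
So $\p_{Q_0}$, being supported on $\F_R$, preserves the grading by $\sigma$. On the other hand $g_-$ changes a monomial only by terms with strictly larger $\sigma$. These terms have $\sigma>0$ and do not contribute to (\ref{first}). Hence
$$
b_m=[t^m]\,\p_{Q_0}\Phi_L.
$$

For $f\in\F_R$, both $y_f$ and $\kappa_f$ involve only the first $R$ periods. So $\p_{Q_0}$ is linear over the variables of the remaining periods, and we may extract the coefficient in these variables first. By Lemma \ref{circle} this turns $\Phi_L$ into $e_{\lambda_{R+1}}\cdots e_{\lambda_L}\Phi_R$. By Theorem \ref{ghkk} iv), $\p_{Q_0}$ acts on $\Phi_R$ as the transport, for the seed $(A_R,\F_R)$, to a generic point close to $\kappa(p|_R)$. It remains to apply (\ref{coef}).
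\end{proof}

\section{The positive basis}\label{secbasis}

\subsection{Linear independence.}

Let $W\subset\V$ be the $\Lambda$-module generated by the vectors $E^av$, for non-negative arrays $a$ of all finite lengths. Each $E_i^{(a)}$ has the form $E^c$ for an array $c$ of length $1$, and so preserves $W$. By (\ref{tri}), $W$ contains all the $b_m$.

The symmetric group acts on $\V$ by permuting simultaneously the colors and the variables $x_\alpha$. It fixes $v$ and commutes with the $E_i^{(a)}$. So it fixes every element of $W$.

For an admissible $R$-stable array $p$ set
$$
B_p:=e_r^{-R}\,b_{p|_R}\in W.
$$
By Theorem \ref{factor} with all $\lambda_j=r$, this does not depend on $R$. Let ${\mathcal B}$ be the set of admissible $p$ with $B_p\ne0$.

\begin{lemma}\label{free}
The vectors $B_p$, $p\in{\mathcal B}$, are linearly independent over $\Q(x)$. In particular ${\mathcal B}$ is finite.
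\end{lemma}

\begin{proof}
Suppose that there is a relation over $\Lambda$. Choose $R$ such that all arrays involved are $R$-stable. After multiplication by a power of $e_r$, we get a $\Q$-linear relation between the non-zero vectors $e_\lambda b_{p|_R}$, where the $\lambda$ are partitions with parts at most $r$. Pad these partitions by zeros to a common length $L-R$. By Theorem \ref{factor} the vectors are $b_m$ for distinct $m\in S_L$. By Corollary \ref{indep} the relation is trivial.

So the $B_p$ are independent over the field of symmetric rational functions. They are fixed by the symmetric group, so by Galois descent they remain independent over $\Q(x)$.
\end{proof}

\subsection{Spanning.}

\begin{proposition}\label{span}
The vectors $B_p$, $p\in{\mathcal B}$, generate $W$ as a $\Lambda$-module.
\end{proposition}

\begin{proof}
For an $R$-stable infinite array $a$ put $[a]:=e_r^{-R}E^{a|_R}v$. By Lemma \ref{circle} this does not depend on $R$. For a finite array $m$ with entries in $\{0,\dots,r\}$, let $\widehat m$ be its extension by the entries $r$. Then $E^mv$ is a power of $e_r$ times $[\widehat m]$. Arrays with an entry larger than $r$ give zero. So the vectors $[a]$ generate $W$.

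Fix $D$, and let $X$ be the set of infinite arrays with $\sum_{i,s}(r-a_{i,s})\le D$. Each of them is $R$-stable for some $R$. It suffices to show that $[a]\in\sum\Lambda B_p$ for all $a\in X$.

{\it Step 1. Compactness.} The set $X$ is compact in the product topology. Let $K_L\subset X$ consist of the arrays $a$ such that all exponents of $\theta_{a|_L}$ have entries at most $r$. It is closed, and $K_{L+1}\subset K_L$ by Theorem \ref{ghkk} iv). The intersection $K=\bigcap_L K_L$ is the set of admissible arrays in $X$.

For each $p\in K$ choose $R(p)$ such that $p$ is $R(p)$-stable, and consider the open set
$$
O_p:=\{a\in X:\ a|_{R(p)}=p|_{R(p)}\}.
$$
There is a finite set $K'\subset K$ such that the $O_p$, $p\in K'$, cover $K$. Again by compactness, they cover $K_L$ for all large $L$.

{\it Step 2. For $a\in X$, the vector $[a]$ lies in the $\Lambda$-span of the $[p]$ with $p\in K'$, $p\ge a$.}
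Take $L$ so large that $K_L$ is covered, $a$ is $L$-stable, and $L\ge R(p)$ for all $p\in K'$. The vector $E^{a|_L}v$ is a combination of the vectors $E^mv$ with $m\in S_L$, $m\ge a|_L$, and with the same sum of entries as $a|_L$. This is trivial if $a|_L\in S_L$, and follows from (\ref{tri}) otherwise.

For such an $m$ we have $\theta_m\in{\mathcal P}_L$, and so $\widehat m\in K_L$. Thus $\widehat m\in O_p$ for some $p\in K'$. Put $R=R(p)$. All entries of $p$ after the period $R$ are maximal, so $p\ge\widehat m\ge a$.

Write $E^mv=E^{p|_R}w$, where $w\in W$ is produced by the periods of $m$ after the $R$-th. The layer $2R$ of $p$ moves $r$ particles out of every even site. So it kills all configurations except $v$. The coefficient of $v$ in $w$ is a symmetric polynomial, since $w$ is fixed by the symmetric group. Hence $E^mv\in\Lambda[p]$.

{\it Step 3.} Let $p\in K'$. By (\ref{tri}) applied to $p|_{R(p)}$, the difference $[p]-B_p$ is a combination of the $[a]$ with $a\in X$, $a>p$. By Step 2 it lies in the $\Lambda$-span of the $[q]$ with $q\in K'$, $q>p$. Descending induction on the finite set $K'$ shows that $[p]\in\sum\Lambda B_q$ for all $p\in K'$. Applying Step 2 once more, we get the same for all $[a]$, $a\in X$.
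\end{proof}

\begin{lemma}\label{irr}
The module $W$ spans $\V(x)$ over $\Q(x)$.
\end{lemma}

\begin{proof}
Number the sites $1,\dots,N$, and identify $\V(x)$ with $(\bigwedge^k\Q^N)^{\otimes r}\otimes\Q(x)$. Let $\mathfrak{sl}_N[z]$ act on the $\alpha$-th factor by evaluation at $z=x_\alpha$. Denote by $X_{ij}$ the matrix units. For $1\le i<N$ the operator $E_i^{(1)}$ is the action of $X_{i+1,i}$, and $E_0^{(1)}$ is the action of $(-1)^{k-1}zX_{1,N}$. These elements generate a Lie algebra containing $z\,\mathfrak{sl}_N[z]$.

So the $\Q(x)$-span of $W$ is preserved by the operators $\sum_\alpha x_\alpha^dZ^{(\alpha)}$, $d\ge1$, where $Z^{(\alpha)}$ is the action of $Z\in\mathfrak{sl}_N$ on the $\alpha$-th factor. By the Vandermonde determinant it is preserved by each $Z^{(\alpha)}$. It contains $v$, and $\V(x)$ is an irreducible module over $\mathfrak{sl}_N^{\oplus r}$.
\end{proof}

\subsection{Positivity.}

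\noindent{\bf Proof of Theorem \ref{basis}.}
By Lemma \ref{free}, Proposition \ref{span} and Lemma \ref{irr}, the weight vectors $B_p$, $p\in{\mathcal B}$, form a basis of $W$ over $\Lambda$, and of $\V(x)$ over $\Q(x)$. Choose $R$ such that all $p\in{\mathcal B}$ are $R$-stable. Let $c$ be the array of length $1$ with $E^c=E_i^{(a)}$. The matrix entries $T_{qp}\in\Lambda$ of this operator satisfy
$$
E^cb_{p|_R}=\sum_{q\in{\mathcal B}}T_{qp}\,b_{q|_R}.
$$
Take $d\ge0$ such that all $e_r^dT_{qp}$ are polynomials, and write $e_r^dT_{qp}=\sum_\lambda T_{qp}^\lambda e_\lambda$ with $T_{qp}^\lambda\in\Q$. Then
\begin{equation}\label{last}
E^c\bigl(e_r^d\,b_{p|_R}\bigr)=\sum_{q,\lambda}T_{qp}^\lambda\;e_\lambda b_{q|_R}.
\end{equation}
Let $L$ be large, and pad all partitions by zeros. By Theorem \ref{factor}, $e_r^db_{p|_R}=b_m$ for some $m\in S_L$. By the same theorem, the vectors $e_\lambda b_{q|_R}$ in (\ref{last}) are the $b_{m'}$ for distinct $m'\in S_{L+1}$. By Corollary \ref{indep}, (\ref{last}) is therefore the unique expansion of $E^cb_m$ in the vectors $b_{m'}$. By Proposition \ref{pos} its coefficients $T_{qp}^\lambda$ lie in $\N$. So $T_{qp}\in\Lambda_+$.

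This proves Theorem \ref{basis}, and with it Theorem \ref{main}. \hfill$\square$

\end{document}
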